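\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\mdcut}{\mathsf{Max}\text{-}\mathsf{DICUT}}
\newcommand{\mcut}{\mathsf{Max}\text{-}\mathsf{CUT}}
\newcommand{\bias}{\mathsf{bias}}
\newcommand{\inj}{\mathsf{inj}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\allowdisplaybreaks

\title{The space exponent of near-optimal single-pass streaming approximation for Max-DICUT}
\author{Claude}
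\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Recent streaming algorithms achieve a $(1/2-\epsilon)$-approximation for Max-DICUT in space $n^{1-g(\epsilon)}$, but the saving $g(\epsilon)$ in the exponent is tiny. It is $\epsilon^{O(1/\epsilon)}$ in the two-pass algorithm of Velusamy, and doubly exponentially small in $1/\epsilon$ in the single-pass algorithm of Azarmehr, Behnezhad, Ferrante, and Saneian [STOC 2026]. We show that the best possible saving in a single pass is $\epsilon^{1/8}$, up to a factor polylogarithmic in $1/\epsilon$. We give a single-pass algorithm for arbitrary graphs with $g(\epsilon)=\Omega(\epsilon^{1/8}/\log^{3/2}(1/\epsilon))$, and we prove that every single-pass algorithm has $g(\epsilon)=O(\epsilon^{1/8})$. The algorithm replaces the simulation of a distributed algorithm by low-degree polynomials in the random walk operator of the graph.
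\end{abstract}

\section{Introduction}
In the maximum directed cut problem we are given a directed graph $G(V,E)$ on $n$ vertices, and we look for a set of vertices that as many edges as possible leave. We write $\mdcut(G)$ for the largest fraction of the edges that leave a single set. A streaming algorithm sees the edges one at a time, in an adversarial order. It achieves an $\alpha$-approximation if, with probability at least $2/3$, it outputs a number between $\alpha\cdot\mdcut(G)$ and $\mdcut(G)$. A random sample of $O(n/\epsilon^2)$ edges gives a $(1-\epsilon)$-approximation, so the question is what can be done in sublinear space. This question has guided much of the work on streaming constraint satisfaction problems (CSPs).

For a single pass, Guruswami, Velingker, and Velusamy \cite{GVV17} obtained ratio $2/5-\epsilon$ in logarithmic space. Chou, Golovnev, and Velusamy \cite{CGV20} raised it to $4/9-\epsilon$ and showed that beating $4/9$ takes $\Omega(\sqrt n)$ space. Saxena, Singer, Sudan, and Velusamy \cite{SSSV23} reached $0.485$ in $\tilde O(\sqrt n)$ space. The limit is $1/2$: by the $\mcut$ lower bound of Kapralov and Krachun \cite{KK19}, any larger constant requires $\Omega(n)$ space.

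This limit can be approached in space $n^{1-g(\epsilon)}$ with $g(\epsilon)>0$. Saxena, Singer, Sudan, and Velusamy \cite{SSSV25} gave a single-pass $(1/2-\epsilon)$-approximation for graphs of bounded degree. Velusamy \cite{Vel25} removed the degree bound using two passes, with $g(\epsilon)=\epsilon^{O(1/\epsilon)}$. Independently, Azarmehr, Behnezhad, Ferrante, and Saneian \cite{ABFS26} removed it in a single pass, with $g(\epsilon)$ doubly exponentially small in $1/\epsilon$. Each of these algorithms simulates a distributed algorithm, due to Censor-Hillel, Levy, and Shachnai \cite{CLS17}, for $\Omega(1/\epsilon)$ rounds. The saving $g(\epsilon)$ is roughly the reciprocal of the size of the neighborhood that the simulation has to collect, and this size is at least exponential in the number of rounds.

In this work, we show that the saving can be polynomial in $\epsilon$, and we find the right power.

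\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $c>0$ such that for every $\epsilon\in(0,1/2)$, a single-pass streaming algorithm achieves a $(1/2-\epsilon)$-approximation for $\mdcut$ on every $n$-vertex graph using
\[O_\epsilon\Big(n^{\,1-c\,\epsilon^{1/8}/\log^{3/2}(1/\epsilon)}\Big)\]
bits of space.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
For every $\epsilon\in(0,1/2)$, every single-pass streaming algorithm that achieves a $(1/2-\epsilon)$-approximation for $\mdcut$ uses $\Omega_\epsilon(n^{1-23\epsilon^{1/8}})$ bits of space. This holds even on simple graphs with $O_\epsilon(n)$ edges.
\end{theorem}

Thus the optimal saving is $\epsilon^{1/8+o(1)}$ as $\epsilon\to0$. Equivalently, the best ratio achievable in one pass and space $n^{1-g}$ is $1/2-g^{8+o(1)}$ as $g\to0$. The two bounds on the saving differ by a factor $O(\log^{3/2}(1/\epsilon))$, which we do not know how to remove.

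\section*{Related work}
\paragraph*{General CSPs.} The ratio $1/2$ is the integrality gap of the basic LP for $\mdcut$, and this gap is now known to be the single-pass threshold for every CSP. Azarmehr, Behnezhad, and Ferrante \cite{ABF26} come within $\epsilon$ of it in space $n^{1-\Omega_\epsilon(1)}$, with a saving whose stated bound is triply exponentially small in $1/\epsilon$. Singer, Tulsiani, and Velusamy \cite{STV26} and Fei, Minzer, and Wang \cite{FMW26} show that beating it takes linear space.

\paragraph*{Hardness below the threshold.} Those lower bounds concern ratios above the threshold. For ratios below $1/2$, Singer \cite{Sin25} conjectured that sketching $\mdcut$ sometimes requires space $n^{1/2+\Omega(1)}$, and suggested that the exponent might tend to $1$ as the ratio tends to $1/2$. Theorem~\ref{thm:lower} is a sharp quantitative form of this statement, and it applies to all streaming algorithms.

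\section{Technical overview}
Space $n^{1-\Theta(1/t)}$ suffices to estimate any statistic of a random walk that is indexed by a tree with $t$ edges and reads the biases of the vertices it visits (Section~\ref{sec:stream}). The task is therefore to approximate $\mdcut$ using trees that are as small as possible.

\paragraph*{One linear system.} Let $b(v)\in[-1,1]$ be the bias of $v$, let $A$ be the random walk operator of the underlying undirected graph, and let $M=I+A$. Put $L=2\,\mdcut(G)-1$ and $U=4\,\mdcut(G)-1$. Any number between $L-\epsilon$ and $U$ yields a $(1/2-O(\epsilon))$-approximation. Suppose for now that no bias is zero, and solve $(|b|+M/2)\zeta=b$, where $|b|$ acts diagonally. The solution lies in $[-1,1]^V$, and a short computation gives
\[L\;\le\;\Exp|b||\zeta|\;\le\;\tfrac12\big(\Exp b^2+\Exp\zeta^2\big)\;\le\;U .\]
The first inequality is LP duality. The last one comes from using $b$ and $\zeta$ as fractional dicuts. So a single linear system already gives ratio $1/2$. Replacing $|b|$ by $\max(|b|,\kappa)$ costs an error of $O(\kappa^2)$ and makes the condition number $O(1/\kappa)$. With $\kappa=\sqrt\epsilon$, Chebyshev polynomials then give trees of size about $\epsilon^{-1/4}$.

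\paragraph*{Large and small biases.} We gain another square root by splitting the biases at a threshold $\delta$. For biases above $\delta$, we solve the system on the subgraph induced by their vertices, where the condition number is $O(1/\delta)$. For biases below $\delta$, we divide a short signed walk average of $b$ by the corresponding unsigned average of $\max(|b|,\kappa)$. The denominator lies in $[\kappa,\delta]$, so the division needs a polynomial of degree about $\sqrt{\delta/\kappa}$. The two costs balance at $\delta\approx\epsilon^{1/4}$, where both are about $\epsilon^{-1/8}$. Since the chain of inequalities above can be tight, most of the work in Section~\ref{sec:cert} goes into creating enough slack to add up the two parts.

\paragraph*{The lower bound.} Call an edge of a subgraph \emph{fresh} if it arrives before all the edges of the subgraph that touch it. Intuitively, an algorithm can extend a stored subgraph for free, but it has to guess each fresh edge. We prove that two fixed graphs that agree on the counts of all subgraphs with at most $t$ fresh edges give rise to streams that cannot be told apart in space $o(n^{1-2/(t+1)})$. We then construct such a pair in which the biases have size about $\delta=t^{-2}$. The two graphs differ in how the biased vertices, whose density is about $\delta/t^4$, lie relative to a hidden bipartition. The resulting gap is about $\delta^2/t^4=t^{-8}$.

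\section*{Bibliographic note}
Vertex biases were used for $\mdcut$ in \cite{FJ15,GVV17}, and the LP that we bound by duality goes back to \cite{Tre98,HZ01}. Trevisan \cite{Tre12} used the bottom of the spectrum of $I+A$ to find cuts. The estimator in Section~\ref{sec:stream} is a variant of the vertex sampling of \cite{SSSV25} and of the combined vertex and edge sampling of \cite{Vel25,ABFS26,ABF26}. The initial sparsification is folklore, and we guess the number of edges as in \cite{ABFS26}. Lower bounds of the form $n^{1-O(1/t)}$ for graph streams originate with Verbin and Yu \cite{VY11}. Our hybrid argument multiplies small advantages in the spirit of the streaming XOR lemma of Assadi and N \cite{AN21}, and the intuition of growing components is from \cite{KK19}. Moment matching and Markov's inequality for polynomials are standard tools for lower bounds in other models \cite{NS94,RRSS09,WY19}.

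\section{Preliminaries}
As in \cite{Vel25}, graphs are unweighted and may have parallel edges but no self-loops. The number of edges $m$ is positive and polynomial in $n$, and we ignore isolated vertices. Running time is not restricted. A random dicut shows that $\mdcut(G)\ge1/4$.

\subsection{The dicut value as a quadratic form}
Let $\deg(v)=\deg^{\rm out}(v)+\deg^{\rm in}(v)$ and $\bias(v)=(\deg^{\rm out}(v)-\deg^{\rm in}(v))/\deg(v)$. For functions on $V$, the expectation $\Exp f$, the inner product $\ip fg=\Exp fg$ and the norms $\|f\|_1,\|f\|_2$ are taken with respect to the distribution $\deg(v)/2m$. We write $\Exp_{uv}$ for the expectation over a uniformly random edge whose endpoints are listed in random order. Let $(Af)(v)$ be the average of $f$ over the other endpoints of the edges at $v$, and let $M=I+A$. Then
\begin{equation}\label{eq:forms}
\ip f{Ag}=\Exp_{uv}f(u)g(v),\qquad \ip f{Mg}=\tfrac12\,\Exp_{uv}\,(f(u)+f(v))(g(u)+g(v)).
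\end{equation}
The operator $A$ is self-adjoint and does not increase the $1$-, $2$- or $\infty$-norm. The spectrum of $M$ lies in $[0,2]$.

A \emph{labeling} is a function $b:V\to[-1,1]$. For $y\in[-1,1]^V$ and $s\in\{\pm1\}^V$, define
\[Q_b(y)=2\ip by-\ip y{Ay},\qquad \lambda(s)=\tfrac12\,\Exp_{uv}|s(u)+s(v)|,\]
and put
\[U(b)=\max_{y\in[-1,1]^V}Q_b(y),\qquad L(b)=\max_{s\in\{\pm1\}^V}\big(\ip bs-\lambda(s)\big).\]
If $b$ changes by at most $\eta$ in every coordinate, then $U(b)$ changes by at most $2\eta$ and $L(b)$ by at most $\eta$.

\begin{lemma}\label{lem:UL}
$U(\bias)=4\,\mdcut(G)-1$ and $L(\bias)=2\,\mdcut(G)-1$.
\end{lemma}
\begin{proof}
The average of $y(u)-y(v)$ over the edges $u\to v$ is $2\ip{\bias}{y}$. Put each vertex $v$ on the left independently with probability $(1+y(v))/2$. Then $u\to v$ is cut with probability $(1+y(u))(1-y(v))/4$, and the average of this over the edges is $(1+Q_{\bias}(y))/4$. This gives the first identity. For $s\in\{\pm1\}^V$, the indicator that $u\to v$ is cut equals $(2+s(u)-s(v)-|s(u)+s(v)|)/4$. Its average is $(1+\ip{\bias}s-\lambda(s))/2$, which gives the second.
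\end{proof}

\subsection{Tree statistics}
\begin{definition}
A \emph{tree monomial} of size $t$ is a rooted tree with at most $t$ edges, together with a bounded function $\phi_x:[-1,1]\to\mathbb R$ for each node $x$. Given a graph $G$ and a labeling $b$, it defines the function
\[v\mapsto\Exp\Big[\prod_x\phi_x(b(v_x))\Big].\]
Here $v_{\rm root}=v$, and each child of $x$ is placed independently at the other end of a uniformly random edge at $v_x$. A \emph{tree polynomial} of size $t$ is a finite sum of tree monomials of size $t$. Its expectation over $v$ is a \emph{tree statistic} of size $t$, written $S(G,b)$.
\end{definition}

A bounded function of $b(v)$ is a tree polynomial of size $0$. Sizes add when tree polynomials are multiplied, and applying $A$ adds one to the size.

\subsection{Polynomial and probabilistic tools}
We use the Chebyshev, Chernoff, Azuma and Pinsker inequalities, and the following results.

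\begin{theorem}[Chebyshev approximation; see \cite{SV14}]\label{thm:cheb}
For $0<a\le a'$ and $\eta\in(0,1/2)$, there is a polynomial $r$ of degree $O(\sqrt{a'/a}\,\log(1/\eta))$ such that $|1-x\,r(x)|\le\eta$ on $[a,a']$.
\end{theorem}

\begin{theorem}[\cite{MG82}]\label{thm:MG}
Given a stream of $N$ items, a deterministic single-pass algorithm with $k$ counters finds, for every item, a nonnegative estimate that is at most its frequency and at least its frequency minus $N/k$.
\end{theorem}

\begin{theorem}[Markov's inequality for polynomials; see \cite{BE95}]\label{thm:markov}
If $f$ is a real polynomial of degree at most $t$, then $\max_{[0,1]}|f'|\le2t^2\max_{[0,1]}|f|$.
\end{theorem}

\begin{corollary}\label{cor:interp}
For $t\ge1$ and $x_*\in(0,1]$, there are finitely many points $x_j\in[0,1]$ and reals $\alpha_j,\beta_j$ with $\sum_j|\alpha_j|\le2t^2$ and $\sum_j|\beta_j|\le2t^4$ such that every polynomial $f$ of degree at most $t$ satisfies
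\[f'(0)=\sum_j\alpha_jf(x_j),\qquad f(x_*)=f(0)+x_*f'(0)+x_*^2\sum_j\beta_jf(x_j).\]
\end{corollary}
\begin{proof}
Give these polynomials the supremum norm on $[0,1]$. By Theorem~\ref{thm:markov} and Taylor's theorem, the functionals $f'(0)$ and $(f(x_*)-f(0)-x_*f'(0))/x_*^2$ have norms at most $2t^2$ and $2t^4$. The space is finite-dimensional, so the unit ball of its dual is the convex hull of the functionals $f\mapsto\pm f(x)$ with $x\in[0,1]$.
\end{proof}

\section{Reduction from \texorpdfstring{$\mdcut$}{Max-DICUT} to small tree statistics}\label{sec:cert}
In this section, we prove the structural result behind the algorithm. We state it for all labelings because the algorithm knows some of the biases only approximately.

\begin{theorem}\label{thm:trees}
There is an absolute constant $\epsilon_0>0$ such that for every $0<\epsilon\le\epsilon_0$, there are tree statistics $S_1,\dots,S_5$ of size $O(\epsilon^{-1/8}\log^{3/2}(1/\epsilon))$ with the following property. For every graph $G$ and every labeling $b$,
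\[L(b)-2\epsilon\;\le\;\max_iS_i(G,b)\;\le\;U(b)+\epsilon .\]
\end{theorem}

\subsection{Five certificates}
\paragraph*{Parameters.} Let $\theta=1/344$. Let $\psi$ be the $j$-fold composition of $x\mapsto(3x-x^3)/2$, where the absolute constant $j$ is chosen so that $\psi(\theta/3)\ge1/2$. The polynomial $\psi$ is odd, maps $[-1,1]$ to itself, and is $\Lambda$-Lipschitz there with $\Lambda=(3/2)^j$. On $[0,1]$ it is increasing and concave, and $\psi(x)\ge x$. Set
\[\kappa=\sqrt\epsilon,\qquad\delta=\frac{\epsilon^{1/4}}{\ln(1/\epsilon)},\qquad\gamma=\frac1{2\Lambda^2},\qquad k=\Big\lceil\frac1\gamma\ln\frac{4\Lambda^2}{\epsilon}\Big\rceil .\]
For small enough $\epsilon_0$, we have $\kappa\le\delta\le\theta/12$ and $2k\delta\le\theta$.

\paragraph*{Large labels.} Let $W=\{v:|b(v)|\ge\delta\}$, let $\chi$ be its indicator, and put $b_1=\chi b$ and $d=\chi\cdot A\chi$. On functions supported on $W$, define $M_Wf=df+\chi Af$. Then
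\begin{equation}\label{eq:MW}
\ip f{M_Wf'}=\tfrac12\,\Exp_{uv}\,\chi(u)\chi(v)(f(u)+f(v))(f'(u)+f'(v)).
\end{equation}
The operator $\Gamma=|b|^{-1}M_W$ is self-adjoint for the inner product $\ip f{f'}_W=\Exp|b|ff'$, and its spectrum lies in $[0,2/\delta]$. With $g=\chi\cdot\mathrm{sign}(b)$, define
\[\zeta=(I+\Gamma/2)^{-1}g,\qquad\xi=(I+\Gamma/8)^{-2}g .\]

\begin{claim}\label{clm:resolvent}
Let $f$ be supported on $W$ with $\|f\|_\infty\le1$, let $\tau>0$, and let $f'=(I+\tau\Gamma)^{-1}f$. Then $\|f'\|_\infty\le1$, and $\ip{|b|f}s\le\ip{|b|f'}s+2\tau\lambda(s)$ for every $s\in\{\pm1\}^V$.
\end{claim}
\begin{proof}
We have $|b|f=|b|f'+\tau M_Wf'$. At a vertex of $W$ where $|f'|$ is largest, this gives
\[(|b|+\tau d)\|f'\|_\infty\le|b|+\tau d\|f'\|_\infty,\]
so $\|f'\|_\infty\le1$. Then $\ip{M_Wf'}s\le\Exp_{uv}|s(u)+s(v)|=2\lambda(s)$ by \eqref{eq:MW}.
\end{proof}
In particular, $\zeta$ and $\xi$ lie in $[-1,1]^V$.

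\paragraph*{Small labels.} Put $b_2=b-b_1$ and $q=\max(|b_2|,\kappa)$, so that $\kappa\le q\le\delta$. Let $P_\pm=((I\pm A)/2)^k$, and define
\[h=\frac{P_-b_2}{P_+q},\qquad z=P_-h,\qquad y=\psi(z),\]
where the division and $\psi$ are applied pointwise. Since $|P_-f|\le P_+|f|$ pointwise, all three functions lie in $[-1,1]^V$.

\paragraph*{The certificates.} With the convention that the integrand of $C_2$ is zero outside $W$, let
\begin{gather*}
C_1=Q_b(\zeta),\qquad C_2=\Exp\frac{b_1^2}{d+|b_1|},\qquad C_3=\tfrac34C_2-\Exp|b|\xi^2-\ip\xi{A\xi},\\
C_4=\Exp b^2,\qquad C_5=-\ip y{Ay},\qquad C^*=\max_iC_i\ \ge 0 .
\end{gather*}

\begin{lemma}\label{lem:sound}
$C^*\le U(b)$.
\end{lemma}
\begin{proof}
The bound on $C_1$ is immediate. Also $C_4\le Q_b(b)$ and $C_5=(Q_b(y)+Q_b(-y))/2$.

For the other two, let $f$ be supported on $W$ with $\|f\|_\infty\le1$. Define $w=(1-|f|)\,b/(d+|b|)$ on $W$ and $w=0$ elsewhere. Both $w+f$ and $w-f$ lie in $[-1,1]^V$, so
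\[U(b)\ge\tfrac12\big(Q_b(w+f)+Q_b(w-f)\big)=Q_b(w)-\ip f{Af}.\]
We have $\ip w{Aw}\le\Exp\,dw^2$ and $d|w|\le|b|$. Therefore
\[Q_b(w)\ge\Exp|b||w|=\Exp\,(1-|f|)\frac{b_1^2}{d+|b_1|}.\]
Taking $f=0$ gives $C_2\le U(b)$. Taking $f=\xi$, and using $|\xi|\le1/4+\xi^2$ and $b^2/(d+|b|)\le|b|$, gives $C_3\le U(b)$.
\end{proof}

\subsection{Bounding the optimum by the certificates}
Fix $s\in\{\pm1\}^V$ and write $\lambda=\lambda(s)$.

\begin{lemma}\label{lem:large}
$\ip{b_1}s\le(1-\theta)(C^*+\lambda)$.
\end{lemma}
\begin{proof}
Let $Z=\Exp|b|\zeta^2$. We prove one bound that is strong when $Z$ is large and one that is strong when $Z$ is small. Both use the following consequence of the AM--GM inequality: for $f$ supported on $W$,
\begin{equation}\label{eq:amgm}
2\,\Exp|b||f|\le C_2+\Exp(d+|b|)f^2 .
\end{equation}

Since $b_1=|b|\zeta+M_W\zeta/2$, we have $2\ip b\zeta=2Z+\ip\zeta{M_W\zeta}$. Also $\ip\zeta{A\zeta}=\ip\zeta{M_W\zeta}-\Exp\,d\zeta^2$. Hence $C_1=2Z+\Exp\,d\zeta^2$. Claim~\ref{clm:resolvent} with $\tau=1/2$ and \eqref{eq:amgm} now give
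\begin{equation}\label{eq:first}
\ip{b_1}s\le\Exp|b||\zeta|+\lambda\le\tfrac12(C_2+C_1-Z)+\lambda\le C^*-Z/2+\lambda .
\end{equation}

Next, substitute $\Exp\,d\xi^2=\ip\xi{M_W\xi}-\ip\xi{A\xi}$ and the definition of $C_3$ into \eqref{eq:amgm}. This gives
\[2\,\Exp|b||\xi|\le C_3+\tfrac14C_2+2\,\Exp|b|\xi^2+\ip\xi{M_W\xi}.\]
Let $\nu$ be the spectral measure of $g$ for $\Gamma$ and $\ip\cdot\cdot_W$. Since $1+\mu/2\le4(1+\mu/8)$ for $\mu\ge0$,
\[2\,\Exp|b|\xi^2+\ip\xi{M_W\xi}=\int\frac{2+\mu}{(1+\mu/8)^4}\,d\nu(\mu)\le128\int\frac{d\nu(\mu)}{(1+\mu/2)^2}=128Z .\]
Two applications of Claim~\ref{clm:resolvent} with $\tau=1/8$ therefore give
\begin{equation}\label{eq:second}
\ip{b_1}s\le\Exp|b||\xi|+\lambda/2\le\tfrac58C^*+64Z+\lambda/2 .
\end{equation}
Average \eqref{eq:first} and \eqref{eq:second} with weights $128/129$ and $1/129$. The terms in $Z$ cancel, and we obtain $\ip{b_1}s\le(1-\frac1{344})C^*+(1-\frac1{258})\lambda$.
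\end{proof}

\begin{lemma}\label{lem:small}
$\ip{b_2}s\le\theta(C^*+\lambda)+\epsilon$.
\end{lemma}
\begin{proof}
We first bound $\ip{b_2}s$ in terms of $\Exp\,q|z|$, and then bound the latter by the certificates.

\paragraph*{From $b_2$ to $qz$.} For any $f$, the value of $A(sf)+s\,Af$ at $v$ is the average of $(s(u)+s(v))f(u)$ over the edges $uv$ at $v$. Hence
\[\Big\|\tfrac{I-A}2(sf)-s\cdot\tfrac{I+A}2f\Big\|_1\le\lambda\|f\|_\infty .\]
The operators $(I\pm A)/2$ do not increase the $1$- or $\infty$-norm. Telescoping over $k$ steps gives
\[\|P_-(sf)-s\,P_+f\|_1\le k\lambda\|f\|_\infty .\]
Apply this with $f=q$ and then with $f=1$, using $\|h\|_\infty\le1$ and $\|b_2\|_\infty\le\delta$:
\[\ip{qz}s=\ip h{P_-(sq)}\ge\ip h{s\,P_+q}-k\delta\lambda=\ip{b_2}{P_-s}-k\delta\lambda\ge\ip{b_2}s-2k\delta\lambda .\]
Since $2k\delta\le\theta$, we conclude that $\ip{b_2}s\le\Exp\,q|z|+\theta\lambda$.

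\paragraph*{The norm of $y$.} We have $z=(I-M/2)^kh$ and $\|h\|_2\le1$. Splitting the spectrum of $M$ at $\gamma$ gives
\[\ip z{Mz}\le\gamma\|z\|_2^2+2e^{-\gamma k}.\]
As $\psi$ is odd and $\Lambda$-Lipschitz, $|y(u)+y(v)|\le\Lambda|z(u)+z(v)|$. By \eqref{eq:forms}, the choice of $\gamma$ and $k$, and $|z|\le|y|$,
\[\ip y{My}\le\Lambda^2\ip z{Mz}\le\tfrac12\|y\|_2^2+\epsilon/2 .\]
Since $C_5=\|y\|_2^2-\ip y{My}$, it follows that $\|y\|_2^2\le2C_5+\epsilon$.

\paragraph*{Bounding $\Exp\,q|z|$.} Let $\eta=\theta/3$. At a vertex where $|z|\le\eta$, concavity of $\psi$ gives $|z|\le2\eta|y|$, so $q|z|\le\eta(q^2+y^2)$. At a vertex where $|z|>\eta$, we have $|y|\ge1/2$, so $q|z|\le\delta\le4\delta y^2\le\eta y^2$. Also $\Exp q^2\le C_4+\kappa^2=C_4+\epsilon$. Thus
\[\Exp\,q|z|\le\eta(C_4+2C_5+2\epsilon)\le\theta C^*+\epsilon .\qedhere\]
\end{proof}

\subsection{Approximating the certificates}
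\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Adding Lemmas~\ref{lem:large} and~\ref{lem:small} gives $\ip bs-\lambda(s)\le C^*+\epsilon$ for every $s$. Together with Lemma~\ref{lem:sound}, this shows that $L(b)-\epsilon\le C^*\le U(b)$. It remains to approximate each $C_i$ within $\epsilon$ by a small tree statistic. The certificate $C_4$ is one already. For the others we use Theorem~\ref{thm:cheb} with $\eta=\epsilon^2$.

\paragraph*{The certificates $C_1,C_2,C_3$.} The functions $\chi$, $g$ and $\chi/|b|$ are bounded functions of $b(v)$. So $d$ is a tree polynomial of size $1$, and applying $\Gamma$ adds one to the size of a tree polynomial supported on $W$. On $W$ we have $d+|b|\in[\delta,2]$. Replacing $1/(d+|b|)$ by its polynomial approximation on this interval changes $C_2$ by at most $\epsilon^2$.

Let $r$ be the polynomial for the interval $[1,1+1/\delta]$, which contains the spectra of $I+\Gamma/2$ and $I+\Gamma/8$. Replace $\zeta$ by $r(I+\Gamma/2)g$ and $\xi$ by $r(I+\Gamma/8)^2g$. The errors are at most $3\epsilon^2$ in the norm of $\ip\cdot\cdot_W$, and hence at most $3\epsilon^2/\sqrt\delta\le3\epsilon^{3/2}$ in the $2$-norm. The certificates $C_1$ and $C_3$ involve $\zeta$ and $\xi$ only through linear and quadratic forms of bounded $2$-norm, so they change by $O(\epsilon^{3/2})$. These three statistics have size $O(\delta^{-1/2}\log(1/\epsilon))$.

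\paragraph*{The certificate $C_5$.} The function $P_+q$ has size $k$ and takes values in $[\kappa,\delta]$. Let $r$ be the polynomial for this interval, and replace $h$ by $(P_-b_2)\cdot r(P_+q)$. This changes $h$, and hence $z$, by at most $\epsilon^2$ at every vertex. Since $\psi$ is a fixed polynomial, $y$ and $C_5$ change by $O(\epsilon^2)$. The resulting statistic has size $O(k\sqrt{\delta/\kappa}\,\log(1/\epsilon))$.

By the choice of $\delta$, $\kappa$ and $k$, both size bounds are $O(\epsilon^{-1/8}\log^{3/2}(1/\epsilon))$. For small enough $\epsilon_0$, all the errors are at most $\epsilon$.
\end{proof}

\section{Single-pass streaming algorithm for \texorpdfstring{$\mdcut$}{Max-DICUT}}\label{sec:stream}
We first estimate tree statistics when an estimate $\hat m$ of the number of edges is given. We may assume that every tree has an edge, by attaching a leaf with $\phi=1$ if needed.

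An \emph{embedding} $\omega$ of a tree $T$ maps its nodes to vertices of $G$, and maps each of its edges to an edge of $G$ joining the corresponding vertices. Directions are ignored, and $\omega$ need not be injective. When the root is drawn from the distribution $\deg(v)/2m$, the walk indexed by $T$ follows $\omega$ with probability
\begin{equation}\label{eq:weight}
w(\omega)=\frac1{2m}\prod_{x\in T}\deg(\omega(x))^{1-\deg_T(x)} .
\end{equation}

\begin{algorithm}[H]
\caption{Single-pass estimation of tree statistics}\label{alg:trees}
\begin{algorithmic}[1]
\Statex \textbf{Parameters:} $n,\hat m,t\in\mathbb N$, and tree statistics of size $t$
\Statex \textbf{Input:} A stream of the edges of a directed graph $G(V,E)$
\State Let $p$ be the power of two with $\hat m^{-1/(8t+4)}\le p<2\hat m^{-1/(8t+4)}$
\State Using a $(2t+2)$-wise independent hash function, \emph{select} each vertex with probability $p$
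\For{every edge $u\to v$ in the stream}
\State Feed $(u,\mathrm{out})$ and $(v,\mathrm{in})$ to the algorithm of Theorem~\ref{thm:MG} with $\lceil\hat m^{3/4}\rceil$ counters
\State Update $m$, and the exact in- and out-degrees of those of $u,v$ that are selected
\State Store the edge with probability $p$, independently
\State Terminate if $m>4\hat m$, or if more than $1200\,p\hat m$ edges and selected vertices are stored
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph*{Post-processing steps of Algorithm~\ref{alg:trees}:}
\begin{enumerate}
\item Call a vertex \emph{heavy} if its estimated in- and out-degrees sum to at least $\hat m^{1/2}$, and \emph{light} otherwise. For a heavy vertex, let $\widetilde\deg$ and $\tilde b$ be the degree and bias computed from these estimates. For a light vertex, let them be the true degree and bias, which are known if the vertex is selected.
\item Call an embedding $\omega$ \emph{visible} if all its edges are stored and all its light vertices are selected. Let $N(\omega)\le2t+1$ be the number of its distinct edges plus the number of its distinct light vertices.
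\item Let $\tilde w$ be \eqref{eq:weight} with $\widetilde\deg$ in place of $\deg$. Estimate each tree monomial by
\[X=\sum_{\omega\text{ visible}}p^{-N(\omega)}\,\tilde w(\omega)\prod_x\phi_x(\tilde b(\omega(x))),\]
and add up these estimates for each statistic.
\end{enumerate}

\begin{theorem}\label{thm:estimate}
Fix $\epsilon>0$, $t\ge1$ and finitely many tree statistics $S_i$ of size $t$, and let $\hat m$ be large enough in terms of these. Algorithm~\ref{alg:trees} uses $O(\hat m^{1-1/(8t+4)}\log(n\hat m))$ bits. If $\hat m/2\le m\le4\hat m$, then $\|\tilde b-\bias\|_\infty\le\epsilon$, and with probability at least $9/10$ every $S_i(G,\tilde b)$ is estimated within $\epsilon$.
\end{theorem}
\begin{proof}
The hidden constants may depend on $t$ and on the statistics.

\paragraph*{Space usage of Algorithm~\ref{alg:trees}.} The algorithm keeps $O(p\hat m+\hat m^{3/4})=O(p\hat m)$ words. The post-processing enumerates the visible embeddings using $O(1)$ more words.

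\paragraph*{Correctness of Algorithm~\ref{alg:trees}.} The expected number of stored edges and vertices is at most $3pm\le12p\hat m$, so the algorithm terminates early with probability at most $1/100$. We ignore termination from now on.

The estimated in- and out-degrees are off by at most $8\hat m^{1/4}$. Hence light vertices have degree at most $2\hat m^{1/2}$. Moreover, $\|\tilde b-\bias\|_\infty=O(\hat m^{-1/4})$ and $\tilde w(\omega)=(1\pm O(\hat m^{-1/4}))w(\omega)$ for every $\omega$. The heavy vertices, $\tilde b$ and $\tilde w$ are determined by the stream and do not depend on the sampling. An embedding $\omega$ is visible with probability exactly $p^{N(\omega)}$. So $\Exp X$ is within $O(\hat m^{-1/4})$ of the statistic of the monomial on $(G,\tilde b)$.

The visibility of $\omega$ and that of $\omega'$ are independent unless the two share an edge or a light vertex. If they do, the covariance of their terms in $X$ is $O(p^{-(2t+1)}w(\omega)w(\omega'))$. In a random embedding drawn from $w$, each edge is uniform and each vertex has distribution $\deg(v)/2m$. Thus two independent random embeddings share an edge or a light vertex with probability at most
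\[\frac{t^2}m+(t+1)^2\,\frac{2\hat m^{1/2}}{2m}=O(\hat m^{-1/2}).\]
Since $p^{-(2t+1)}\le\hat m^{1/4}$, the variance of $X$ is $O(\hat m^{-1/4})$. Chebyshev's inequality and a union bound over the finitely many monomials complete the proof.
\end{proof}

If $\hat m$ is below the constant required by the theorem, we store the first $4\hat m$ edges instead and compute the statistics exactly. We can now give the algorithm for arbitrary graphs.

\begin{algorithm}[H]
\caption{Single-pass streaming algorithm for $\mdcut$}\label{alg:main}
\begin{algorithmic}[1]
\Statex \textbf{Parameters:} $n\in\mathbb N$, $0<\epsilon\le\epsilon_0$
\Statex \textbf{Input:} A stream of the edges of a directed graph $G(V,E)$ on $n$ vertices
\State Let $S_1,\dots,S_5$ be the statistics of Theorem~\ref{thm:trees}, and let $t$ be their size
\State Set $m_0=\lceil Cn/\epsilon^2\rceil$ for a large absolute constant $C$, and count the edges
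\For{$j=0,1,\dots,O(\log n)$ in parallel}
\State Keep each edge independently with probability $\min(1,m_0/2^j)$
\State Run Algorithm~\ref{alg:trees} on the kept edges with $\hat m=\min(2^j,m_0)$
\EndFor
\State Let $\hat S$ be the largest of the five estimates from the run with $2^j\le m<2^{j+1}$
\State Output $(1+\hat S)/4-2\epsilon$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Algorithm~\ref{alg:main} uses $O_\epsilon(n^{1-1/(8t+4)}\log^2n)=O_\epsilon(n^{1-1/(8t+5)})$ bits, where $t=O(\epsilon^{-1/8}\log^{3/2}(1/\epsilon))$.

Let $G'$ be the graph of kept edges in the chosen run. If $2^j\le m_0$, then $G'=G$. Otherwise the expected number of kept edges is between $m_0$ and $2m_0$, and we apply the Chernoff bound with a union bound over the $2^n$ dicuts. In both cases, with probability at least $9/10$, the graph $G'$ has between $\hat m/2$ and $4\hat m$ edges and $|\mdcut(G')-\mdcut(G)|\le\epsilon$.

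Suppose that this holds and that the estimates of Theorem~\ref{thm:estimate} are accurate. This has probability at least $4/5$. Applying Theorem~\ref{thm:trees} and Lemma~\ref{lem:UL} to $G'$ gives
\begin{align*}
\hat S&\le U(\tilde b)+2\epsilon\le4\,\mdcut(G')-1+4\epsilon\le4\,\mdcut(G)-1+8\epsilon,\\
\hat S&\ge L(\tilde b)-3\epsilon\ge2\,\mdcut(G')-1-4\epsilon\ge2\,\mdcut(G)-1-6\epsilon .
\end{align*}
So the output lies between $\mdcut(G)/2-7\epsilon/2$ and $\mdcut(G)$. As $\mdcut(G)\ge1/4$, it is a $(1/2-14\epsilon)$-approximation. Running the algorithm with parameter $\min(\epsilon/14,\epsilon_0)$ proves the theorem.
\end{proof}

\section{Single-pass lower bound}\label{sec:lower}
\begin{definition}
A \emph{timed graph} is a directed graph without isolated vertices in which every edge has a time in $\{1,\dots,T\}$, no two edges join the same pair of vertices, and edges with equal times are vertex-disjoint. An edge is \emph{fresh} if neither of its endpoints lies on an edge with a smaller time.

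We write $\inj(F,H)$ for the number of injective maps $V(F)\to V(H)$ that send every edge to an edge with the same direction and time. Timed graphs $H$ and $H'$ are \emph{$t$-alike} if $\inj(F,H)=\inj(F,H')$ for every timed graph $F$ with at most $t$ fresh edges.
\end{definition}

\subsection{Alike graphs are hard to distinguish}
\begin{lemma}\label{lem:hybrid}
Let $t\ge1$, and let $H,H'$ be $t$-alike with $\mdcut(H')<\alpha\cdot\mdcut(H)$. Then every single-pass $\alpha$-approximation algorithm uses $\Omega(n^{1-2/(t+1)})$ bits, even on simple graphs with $O(n)$ edges. The hidden constants depend only on $H$, $H'$, $t$ and $\alpha$.
\end{lemma}
\begin{proof}
A single edge is fresh, so $H$ and $H'$ have the same number $r_c$ of edges with time $c$. Let $r=\sum_cr_c$. Each graph has at most $2r$ vertices. Let $\beta>0$ be a small constant, $N=\lfloor\beta n\rfloor$ and $\ell=\lceil\beta N\rceil$.

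\paragraph*{The streams.} A \emph{copy} of $H$ is drawn as follows. List the edges as $e_1,\dots,e_r$ in order of time, breaking ties uniformly at random, and give every vertex an independent uniform name in $\{1,\dots,n\}$. Let $a_j$ be the ordered pair of names of $e_j$. The stream for $H$ is made of $N$ independent copies and has $r$ blocks. Block $j$ contains the pair $a_j$ of every copy, together with $\ell$ independent uniform \emph{noise} pairs, in uniformly random order. The stream for $H'$ is defined in the same way.

The expected number of loops and repeated unordered pairs is $O(r^4\beta)$. The expected fraction of edges of copies that have an endpoint whose name is shared with another vertex of some copy is $O(r\beta)$. The remaining edges of copies form a subgraph of $N$ disjoint copies of $H$, and the noise is an $O(\beta)$ fraction of the stream. So with probability at least $0.98$, for small $\beta$, the stream is a simple graph whose value is within $O(r\beta)$ of $\mdcut(H)$. The same holds for $H'$.

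For small enough $\beta$, an $\alpha$-approximation algorithm therefore distinguishes the two streams with advantage at least $1/4$. Fix its random coins so as to keep this advantage, and let it ignore loops. Let $s$ be its space and put $\rho=\sqrt{2s/\ell}$. We may assume $\rho\le1$, since otherwise $s=\Omega(n)$.

\paragraph*{Changing one copy.} We replace the copies of $H$ by copies of $H'$ one at a time. Consider one step, and condition on the other $N-1$ copies and on the positions of their pairs. In each block, the remaining $\ell+1$ positions hold the noise and, at a uniformly random one of them, the pair of the copy being replaced. Let $K_j^a$ be the transition matrix of the memory state across block $j$ when this pair is $a$. Put $K_j=\Exp_aK_j^a$ for uniform $a$, and $\Delta_j^a=K_j^a-K_j$.

\begin{claim}\label{clm:info}
For every row vector $u$, we have $\Exp_a\|u\Delta_j^a\|_1\le\rho\|u\|_1$, where $\|\cdot\|_1$ now denotes the sum of the absolute values of the entries.
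\end{claim}
\begin{proof}
It suffices to take $u$ to be the indicator of one state. Fill the $\ell+1$ positions with independent uniform pairs $X_0,\dots,X_\ell$, and let $Y$ be the state after the block. Then $uK_j$ is the law of $Y$, and $uK_j^a$ is the average over $i$ of the law of $Y$ given $X_i=a$. By independence, $\sum_iI(X_i;Y)\le H(Y)\le s$. Pinsker's inequality and concavity of the square root give
\[\Exp_a\|u\Delta_j^a\|_1\le\frac1{\ell+1}\sum_i\sqrt{2I(X_i;Y)}\le\rho .\qedhere\]
\end{proof}

The law of the final state is $\Exp\big[u_0\prod_{j=1}^r(K_j+\Delta_j^{a_j})\big]$, where $u_0$ is the indicator of the initial state. Expand the product into $2^r$ terms, indexed by the set $I$ of blocks that contribute a factor $\Delta$. Condition further on the \emph{pattern} $F$, which is the timed graph formed by the indexed edges $(e_j)_{j\in I}$, up to renaming of its vertices. After averaging over the names, the term becomes a vector $u(I,F)$ that is the same for $H$ and for $H'$. If $F$ has $i_c$ edges with time $c$, then it occurs in a copy of $H$ with probability
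\[\frac{\inj(F,H)}{\prod_cr_c(r_c-1)\cdots(r_c-i_c+1)} .\]
Hence the patterns with at most $t$ fresh edges contribute equally for $H$ and for $H'$.

Now let $F$ have more than $t$ fresh edges, and multiply the factors from left to right. A factor $K_j$ does not increase the norm, and a factor $\Delta_j^{a_j}$ at most doubles it. If $e_j$ is fresh in $F$, then it is disjoint from all $e_i$ with $i\in I$ and $i<j$. In that case $a_j$ is uniform and independent of the product so far, and Claim~\ref{clm:info} shows that the expected norm shrinks by a factor $\rho$. Thus $\|u(I,F)\|_1\le2^r\rho^{t+1}$.

It follows that one replacement changes the law of the final state by at most $4^r\rho^{t+1}$ in total variation. So $N\cdot4^r\rho^{t+1}\ge1/4$, which gives $s=\Omega(\ell N^{-2/(t+1)})=\Omega(n^{1-2/(t+1)})$.
\end{proof}

\subsection{From approximate counts to exact counts}
Let $\cF$ be the set of connected timed graphs with at most $t$ fresh edges, up to isomorphism. At each time, the number of vertices touched so far at most doubles, apart from the endpoints of new fresh edges. So these graphs have at most $t2^T$ vertices, and $\cF$ is finite.

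Let $e(H)$ be the number of edges of $H$, and let $\opt(H)=e(H)\cdot\mdcut(H)$. The quantities $e$, $\opt$ and $\inj(F,\cdot)$ for $F\in\cF$ are additive over disjoint unions. We extend them linearly to \emph{mixtures}, that is, to finite formal combinations of timed graphs with nonnegative real weights.

\begin{lemma}\label{lem:exact}
Let $\eta>0$, and let $\cH,\cH'$ be mixtures with $|\inj(F,\cH)-\inj(F,\cH')|\le\eta$ for all $F\in\cF$. Then there are $t$-alike timed graphs $H,H'$ and a number $R>0$ such that $e(H)/R$, $\opt(H)/R$, $e(H')/R$, $\opt(H')/R$ are within $O_{T,t}(\eta)$ of $e(\cH)$, $\opt(\cH)$, $e(\cH')$, $\opt(\cH')$, respectively.
\end{lemma}
\begin{proof}
First make the weights rational, changing each of these quantities and each count by at most $\eta$. When $\cF$ is ordered by number of edges, the matrix $(\inj(F,F'))_{F,F'\in\cF}$ is triangular with positive diagonal. So there are rationals $c_{F'}=O_{T,t}(\eta)$ with
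\[\inj(F,\cH)-\inj(F,\cH')=\sum_{F'\in\cF}c_{F'}\,\inj(F,F')\qquad\text{for all }F\in\cF .\]
Add $F'$ with weight $|c_{F'}|$ to $\cH'$ if $c_{F'}>0$, and to $\cH$ if $c_{F'}<0$. Multiply all the weights by a common denominator $R$ and take disjoint unions. This gives graphs $H,H'$ whose counts agree on $\cF$.

For disconnected $F=F_1\sqcup F_2$ with at most $t$ fresh edges, we use induction on the number of vertices. Classifying pairs of injective maps by their overlap gives
\[\inj(F_1,H)\,\inj(F_2,H)=\inj(F,H)+\sum_{F'}\inj(F',H).\]
The sum is over the ways of identifying at least one vertex of $F_1$ with a vertex of $F_2$, in a one-to-one manner, so that the result $F'$ is a timed graph once identical edges are merged. Each $F'$ has fewer vertices than $F$. It also has at most $t$ fresh edges, because a fresh edge of $F'$ is fresh in whichever of $F_1,F_2$ contains it. The same identity holds for $H'$, which completes the induction.
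\end{proof}

\subsection{The hard graphs}
Fix $t\ge1$ and set
\[\delta=\frac1{64t^2},\qquad x_*=\frac\delta{128t^4}.\]
Let $D$ be a large multiple of $1/\delta$, and let $T=\delta D+2D$. For $0\le a_0,a_1\le x\le1$, $\sigma\in\{0,1\}$ and even $h$, we define a random timed graph.

Its vertices form four \emph{parts} $V_0^+,V_1^+,V_0^-,V_1^-$, each of size $h$. The subscript is the \emph{side}, taken modulo $2$, and the superscript is the \emph{sign}. In each part $V_i^\pm$, independently choose uniformly random disjoint subsets $P_i^\pm$ and $X_i^\pm$ with
\[|P_i^\pm|=(1-x)h,\qquad|X_i^+|=|X_{1-i}^-|=a_ih,\]
rounded down to even integers. The edges come from independent uniformly random perfect matchings.
\begin{enumerate}
\item \emph{Bias edges.} At each of the first $\delta D$ times, and for each $i$, add a perfect matching directed from $X_i^+$ to $X_{1-i}^-$.
\item \emph{Anchor edges.} At each of the next $D$ times, and for each sign, add a perfect matching between $P_0^\pm$ and $P_1^\pm$ if $\sigma=1$. If $\sigma=0$, add a perfect matching inside each of these two sets. Direct each edge at random.
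\item \emph{Late edges.} At each of the last $D$ times, do the same with $V_i^\pm$ in place of $P_i^\pm$.
\end{enumerate}
Finally, delete all edges whose pair of endpoints is repeated, and then all isolated vertices. As $h\to\infty$ with the other parameters fixed, the expected number of deleted edges is $O(1)$. The degrees are at most $T$, so the deletion changes the expectations of $e$, $\opt$ and $\inj(F,\cdot)$ for $F\in\cF$ by $O(1)$, and we ignore it below.

Let $\cH^\sigma(x,a_0,a_1)$ be the mixture that gives each outcome its probability divided by $Dh$. All limits below are as $h\to\infty$.

\begin{claim}\label{clm:counts}
For every $F\in\cF$, there is a polynomial $\Phi_F(x,a_0,a_1)$ of degree at most $t$, symmetric in $a_0$ and $a_1$, such that
\[\inj(F,\cH^1(x,a_0,a_1))\to\Phi_F(x,a_0,a_1),\qquad\inj(F,\cH^0(x,a,a))\to\Phi_F(x,a,a).\]
\end{claim}
\begin{proof}
Each matched set is empty or has size $\Omega(h)$, so the expected count of $F$ is $O(h^{|V(F)|-e(F)})$. If $F$ is not a tree, we may take $\Phi_F=0$.

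Let $F$ be a tree. An \emph{early component} is a connected component of the subgraph formed by its bias and anchor edges. An edge of smallest time in an early component is fresh in $F$, so there are at most $t$ early components. If a vertex of $F$ lies on both a bias edge and an anchor edge, then the count is zero, so assume that this does not happen.

A \emph{placement} assigns a part to every vertex of $F$, consistently with the three rules above. It is determined by the part of one fixed vertex, and whether it exists depends only on the sign of that part. So the number of placements does not depend on $\sigma$, and exchanging the two sides maps placements to placements.

Fix a placement. It is followed by $(1+o(1))h^{|V(F)|}$ injective maps. An early component with $j$ vertices must land in sets of a common density $\varrho$, where $\varrho=1-x$ for anchor edges and $\varrho\in\{a_0,a_1\}$ for bias edges. If $\varrho=0$, the count is zero. Otherwise the vertices land in these sets with probability $(1+o(1))\varrho^j$. Given this, the $j-1$ edges are present, ignoring random directions, with probability $(1+o(1))(\varrho h)^{-(j-1)}$. Each late edge contributes a factor $(1+o(1))/h$, and each of the $e'$ anchor and late edges has the right direction with probability $1/2$. The limit is therefore
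\[\frac{2^{-e'}}D\sum_{\text{placements}}\ \prod_{\text{early components}}\varrho .\]
For $\sigma=1$, this is a polynomial of degree at most $t$ that is symmetric in $a_0$ and $a_1$. When $a_0=a_1$, all placements have the same product, and it does not depend on $\sigma$.
\end{proof}

\begin{claim}\label{clm:values}
For each of these mixtures, $e$ tends to $\delta(a_0+a_1)+4-2x\in[2,4]$. Moreover, up to additive terms $o(1)$,
\begin{align*}
\opt(\cH^1(x,a_0,a_1))&\ge e/2+\delta(a_0-a_1)/2,\\
\opt(\cH^0(x,0,0))&\le e/4+O(D^{-1/2}),\\
\opt(\cH^0(x,x,x))&\le e/4+4\delta^2+O(D^{-1/2}),
\end{align*}
where $e$ refers to the mixture on the left and the hidden constants are absolute.
\end{claim}
\begin{proof}
The limit of $e$ follows by counting the three kinds of edges. For $\sigma=1$, consider the dicut from side $0$ to side $1$. It cuts all the bias edges out of $X_0^+$, none of those out of $X_1^+$, and half of the other edges in expectation. This gives the first bound.

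Let $\sigma=0$, and condition on the sets $P_i^\pm,X_i^\pm$. Fix a dicut $y\in\{\pm1\}^V$. Define its \emph{surplus} to be the number of edges it cuts, minus a quarter of all the edges, divided by $Dh$. An edge $v\to v'$ contributes $(y(v)-y(v')-y(v)y(v'))/(4Dh)$. A randomly directed perfect matching inside a set $B$ thus contributes $-(|B|\bar y_B^2/8+O(1))/(Dh)$ in expectation, where $\bar y_B$ is the average of $y$ on $B$. For $\cH^0(x,0,0)$, the expected surplus is therefore at most $o(1)$.

For $\cH^0(x,x,x)$, each part consists of its sets $X$ and $P$ and of $O(1)$ other vertices. Put $u=\frac1h\sum_{v\in X}y(v)$ and $w=\frac1h\sum_{v\in P}y(v)$. Up to $o(1)$, the late and anchor edges inside the part contribute at most
\[-\tfrac18(u+w)^2-\tfrac18w^2\le-\tfrac1{16}u^2\]
in expectation. The bias edges from a set $X^+$ to a set $X^-$ contribute
\[\tfrac\delta4\big(u^+-u^--u^+\bar y_{X^-}\big)\le\tfrac\delta2\big(|u^+|+|u^-|\big).\]
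Since $\delta|u|/2-u^2/16\le\delta^2$ and there are four parts, the expected surplus is at most $4\delta^2+o(1)$.

It remains to pass from a fixed dicut to the best one. For $\sigma=0$, each directed matching can be generated from a uniformly random permutation, and a transposition changes the number of cut edges by at most $2$. Exposing the permutations entry by entry gives a martingale with $O(Dh)$ bounded increments. By Azuma's inequality, the number of edges cut by $y$ is subgaussian with variance proxy $O(Dh)$. The expected maximum deviation over the $2^{4h}$ dicuts is thus $O(h\sqrt D)$, which is $O(D^{-1/2})$ after dividing by $Dh$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The bound is trivial if $\epsilon>2^{-28}$. Otherwise, let $t=\lfloor(2^{28}\epsilon)^{-1/8}\rfloor\ge1$. Then $\epsilon\le2^{-28}t^{-8}$ and $2/(t+1)\le23\epsilon^{1/8}$. By Lemma~\ref{lem:hybrid}, it suffices to find $t$-alike graphs with
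\begin{equation}\label{eq:goal}
\tfrac12\,\mdcut(H)-\mdcut(H')>2^{-28}t^{-8}.
\end{equation}

\paragraph*{Matching the counts.} Fix $F\in\cF$, and consider the polynomials
\[f_0(x)=\Phi_F(x,0,0),\qquad f_1(x)=\Phi_F(x,x,0),\qquad f_2(x)=\Phi_F(x,x,x).\]
They agree at $0$, and the symmetry of $\Phi_F$ gives $2f_1'(0)=f_0'(0)+f_2'(0)$. By Corollary~\ref{cor:interp},
\begin{equation}\label{eq:identity}
f_1(x_*)=f_0(0)+\frac{x_*}2\sum_j\alpha_j\big(f_0(x_j)+f_2(x_j)\big)+x_*^2\sum_j\beta_jf_1(x_j),
\end{equation}
and the points and coefficients do not depend on $F$. We move the negative terms to the left and realize each side by a mixture:
\begin{align*}
\cH&=\cH^1(x_*,x_*,0)+\frac{x_*}2\sum_{\alpha_j<0}|\alpha_j|\big(\cH^1(x_j,0,0)+\cH^1(x_j,x_j,x_j)\big)+x_*^2\sum_{\beta_j<0}|\beta_j|\,\cH^1(x_j,x_j,0),\\
\cH'&=\cH^0(0,0,0)+\frac{x_*}2\sum_{\alpha_j>0}\alpha_j\big(\cH^0(x_j,0,0)+\cH^0(x_j,x_j,x_j)\big)+x_*^2\sum_{\beta_j>0}\beta_j\,\cH^1(x_j,x_j,0).
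\end{align*}
By Claim~\ref{clm:counts} and \eqref{eq:identity}, $\inj(F,\cH)-\inj(F,\cH')\to0$ for every $F\in\cF$. In particular, $e(\cH)$ and $e(\cH')$ have a common limit $e$. On each side the coefficients sum to between $1$ and $1+2t^2x_*+2t^4x_*^2\le2$, so $2\le e\le8$.

\paragraph*{Separating the values.} Claim~\ref{clm:values} gives $\opt(\cH)\ge e/2+\delta x_*/2-o(1)$. For $\cH'$, we use the same claim, and we bound the contribution of the last sum by its number of edges. This gives
\[\opt(\cH')\le\frac e4+t^2x_*\cdot4\delta^2+2t^4x_*^2\cdot4+O(D^{-1/2})+o(1).\]
By the choice of $\delta$ and $x_*$, the second and third terms both equal $\delta x_*/16$. Choose $D$ so large that the fourth term is at most $\delta x_*/16$ as well. Then
\[\frac{\opt(\cH)}{2\,e(\cH)}-\frac{\opt(\cH')}{e(\cH')}\ge\frac{\delta x_*}{16e}-o(1)\ge2^{-26}t^{-8}-o(1).\]
The parameters $T$ and $t$ do not depend on $h$. So for large enough $h$, Lemma~\ref{lem:exact} turns $\cH$ and $\cH'$ into $t$-alike graphs that satisfy \eqref{eq:goal}.
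\end{proof}

\end{document}
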